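\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}
\title{Aperiodic tiles of almost every cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A finite subset of $\Z^d$ is an aperiodic tile if it tiles by
translations, but never periodically. Szegedy proved that its cardinality
cannot be prime, and Greenfeld and Tao asked how few prime factors it can
have. We prove that every sufficiently large integer with at least five
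prime factors, counted with multiplicity, is the cardinality of an
aperiodic tile. In particular, the periodic tiling conjecture fails for
squarefree cardinalities, and for cardinality $p^5$ at every large prime
$p$. We also prove that the cardinalities of aperiodic tiles of $\Z^3$
have natural density one. Both proofs encode an arithmetic puzzle on
three families of lines by rainbow conditions on a coloring, and combine
these conditions into one tile of prescribed size. Cardinalities with
at most four prime factors are not decided here.
\end{abstract}
\maketitle

\section{Introduction}
Write $\Z_n=\Z/n\Z$, and let $\Omega(n)$ be the number of prime factors
of $n$, counted with multiplicity. For subsets $A,C$ of an abelian group
$G$, the notation $A\oplus C=G$ means that the translates $A+c$, $c\in C$,
partition $G$. We then call $A$ a \emph{tile} and $C$ a \emph{complement}.
A set or function is \emph{periodic} if it is invariant under a subgroup
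of finite index. A finite tile is \emph{aperiodic} if none of its
complements is periodic.

The periodic tiling conjecture asserted that aperiodic tiles do not
exist; see~\cite{LW,GT}. It holds in $\Z$ by Newman~\cite{Newman} and in
$\Z^2$ by Bhattacharya~\cite{Bh}. Greenfeld and Tao~\cite{GT} disproved it
in high dimension. A counterexample in $\Z^3$ was given by
OpenAI~\cite{OAI}, and Demaine and Langerman~\cite{DL} adapted it to prove
that tiling $\Z^3$ by one tile is undecidable.

The cardinality of a tile can force periodicity in every dimension.
Call $n$ \emph{forcing} if no $\Z^d$ contains an aperiodic tile with $n$
points. Szegedy~\cite{Szegedy} proved that all primes and the number $4$
are forcing; see also Horak and Kim~\cite{HK}. Tan and Zhang~\cite{TZ}
added $9$ and the numbers $2p$, with $p$ an odd prime. Greenfeld and
Tao~\cite[Question~10.4]{GT} asked how few prime factors the cardinality
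of an aperiodic tile can have. The counterexamples cited above have
special arithmetic: that of~\cite{GT} is built from a large $2$-group,
and that of~\cite{OAI} from a group whose order has millions of prime
factors. We show that five prime factors suffice, whichever primes they
are, provided that their product is large.

\begin{theorem}\label{thm:main}
The following statements hold.
\begin{enumerate}
\item There is an absolute constant $n_0$ such that every $n\ge n_0$ with
$\Omega(n)\ge5$ is the cardinality of an aperiodic tile of $\Z^d$, for
some $d=O(\log^2n)$.
\item The cardinalities of aperiodic tiles of $\Z^3$ form a set of
natural density one.
\end{enumerate}
\end{theorem}

Thus $\Omega$ is bounded on the forcing integers. Szegedy's theorem
extends neither to all squarefree cardinalities nor to all powers of any
one prime. By Landau's estimate~\cite[Theorem~437]{HW}, the number of
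forcing integers up to $X$ is $O(X(\log\log X)^3/\log X)$, while the
primes alone supply $(1+o(1))X/\log X$ of them. The dimension in (ii) is
the least possible, by Bhattacharya's theorem.

We follow the general plan of Greenfeld and Tao~\cite{GT,GTU}: express a
$p$-adic puzzle by simultaneous tiling equations, and stack the equations.
Several devices from~\cite{OAI} are also used, and are credited where
they occur. The main new steps are a puzzle with only three line
directions, and its encoding by tiles whose size is an arbitrary product
of four primes, with a polylogarithmic number of equations.

Section~\ref{sec:tests} relates rainbow conditions to tiles of prescribed
cardinality, and Section~\ref{sec:puzzle} introduces the puzzle.
Sections~\ref{sec:five} and~\ref{sec:three} prove the two parts of
Theorem~\ref{thm:main}. Section~\ref{sec:conclusion} states what is left
undecided. Throughout, $[P]$ is $1$ if the statement $P$ holds and $0$
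otherwise, and $\partial_g\phi(x)=\phi(x+g)-\phi(x)$. Implied constants
are absolute.

\section{Colorings, tests and tiles}\label{sec:tests}
Let $G$ be a finitely generated abelian group, and let $H\le G$ have
finite order $m\ge2$. A \emph{coloring} is a map $F:G\to H$ with
\[
 F(x+h)=F(x)+h\qquad(x\in G,\ h\in H).
\]
A \emph{test} is a list $A$ of $m$ elements of $G$. A coloring
\emph{passes} it if, for every $x$, the $m$ colors $F(x+a)$, $a\in A$, are
distinct. A \emph{system of order $m$} is a finite family of tests, and a
\emph{solution} is a coloring that passes all of them. The system is
\emph{aperiodic} if it has a solution but no periodic solution.

The formula $C=-F^{-1}(0)$ is a bijection between colorings and
complements of $H$, and $F(x+a)=h$ holds exactly when $h-x\in a+C$.
Solutions therefore correspond to common complements of $H$ and all the
tests. This correspondence preserves periodicity. A test that is passed
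by some coloring has no repeated entries, so we may regard it as a set.

The next proposition combines the random stacking of~\cite[\S3]{GT} with
the use of bumps and dents to remove torsion, as in Meyerovitch, Sanadhya
and Solomon~\cite{MSS}. We perform both steps at once, so that the
cardinality is multiplied by a single integer of our choice.

\begin{proposition}[Stacking with prescribed cardinality]\label{prop:stack}
There is an absolute constant $C_0$ with the following property. Suppose
that a group with $d$ generators carries an aperiodic system of order $m$
with fewer than $t$ tests. Then, for every integer $N\ge C_0(dt)^3$, there
is an aperiodic tile of $\Z^d$ with exactly $mN$ points.
\end{proposition}

\begin{proof}
\emph{Choosing the levels.}
Put $L=24d^2$. We first find disjoint sets $E_1,\ldots,E_t\subset\Z$, each
a union of intervals of at least $L$ integers, which together form a
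complete residue system modulo $N$ and satisfy
\begin{equation}\label{eq:differences}
 \{0,\pm1,\ldots,\pm(N-1)\}\subset E_i-E_i\qquad(1\le i\le t).
\end{equation}
Cut $\{0,\ldots,N-1\}$ into $M=\lfloor N/L\rfloor$ intervals with lengths
in $[L,2L)$. Give each interval a label in $\{1,\ldots,t\}$ and a shift in
$\{0,N\}$, uniformly and independently. Let $E_i$ be the union of the
shifted intervals with label $i$.

Fix $i$ and $0<\delta<N$. A proper arc of $\Z_N$ is not invariant under
translation by $\delta$. Hence each interval $J$ contains a point $x$ for
which $x+\delta\bmod N$ lies in another interval $J'$. With probability
$(2t)^{-2}$, the choices at $J$ and $J'$ put both $x$ and $x+\delta$ in
$E_i$. An interval occurs as $J'$ at most three times, so at least $M/7$
of the pairs $\{J,J'\}$ are mutually disjoint. Thus
\eqref{eq:differences} fails with probability at most
$tN\exp(-M/(28t^2))$. This is less than one when $C_0$ is large enough.

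\emph{Constructing the tile.}
Write $G=\Z^d/\Lambda$; here $\Lambda\ne0$ because $G$ has torsion. Let
$A_1,\ldots,A_t\subset\Z^d$ be $m$-point lifts of $H$ and of the tests,
with repetitions if necessary. Let $e$ be the last basis vector, let
$\iota$ multiply the last coordinate by $N$, and put
\[
 B=\bigcup_{i=1}^t(\iota A_i+E_ie).
\]
Then $|B|=mN$. A solution gives a $\Lambda$-invariant common complement
$C$ of the $A_i$. Considering each coset of $\iota\Z^d$ separately shows
that $B\oplus\iota C=\Z^d$.

A \emph{run} of a finite set is a maximal string of consecutive points in
the direction $e$. Every run of $B$ has at least $L=6k^2$ points, where
$k=2d$. Inside one run choose disjoint intervals $D_1,\ldots,D_k$ with
$|D_j|=k+j-1$, leaving $k+1$ pieces of at least $2k$ points each.
Choose generators $\lambda_1,\ldots,\lambda_k$ of $\iota\Lambda$ such
that the mutual distances of $0,\lambda_1,\ldots,\lambda_k$ exceed
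$1+\operatorname{diam}B$. To obtain them, take a list of $d$ nonzero
generators and multiply each by two different primes, with the $2d$
primes increasing rapidly. Define
\[
 T=\Bigl(B\setminus\bigcup_jD_j\Bigr)\cup\bigcup_j(D_j+\lambda_j).
\]
The set $T$ has $mN$ points, and it has the same
$\iota\Lambda$-invariant complements as $B$. In particular it is a tile.

\emph{Excluding periodic complements.}
Suppose that $T\oplus Y=\Z^d$ with $Y$ periodic, and let $y\in Y$. The
interval $y+D_j$ is disjoint from $y+T$, but the two points adjoining its
ends belong to $y+T$. It is therefore partitioned into whole runs of
other translates. Every run of $T$ has at least $k$ points and
$|D_j|<2k$, so only one run is used. The only run of this length is
$D_j+\lambda_j$. Hence $Y-\lambda_j\subset Y$, and periodicity turns this
inclusion into an equality. Thus $Y$ is $\iota\Lambda$-invariant and
$B\oplus Y=\Z^d$.

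Write each $y\in Y$ as $\iota c(y)+\rho(y)e$, with $0\le\rho(y)<N$.
Suppose that $c(y)+a=c(y')+a'$ with $a,a'\in A_i$. By
\eqref{eq:differences}, there are $j,j'\in E_i$ with
$\rho(y)+j=\rho(y')+j'$. Then $y+\iota a+je=y'+\iota a'+j'e$, so $y=y'$.
It follows that $c$ is injective and that the translates of $A_i$ by
$c(Y)$ are disjoint. The set $c(Y)$ is periodic and $\Lambda$-invariant,
and its density is $N/(mN)=1/m$. It is therefore a complement of every
$A_i$, and gives a periodic solution of the system. This is a
contradiction.
\end{proof}

A \emph{component of modulus $n$} of a coloring is a map
$\phi=\pi\circ F$, where $\pi:H\to\Z_n$ is a surjective homomorphism and
$n\ge2$. Components are \emph{independent} if their homomorphisms are
jointly surjective. All our systems consist of the four kinds of test in
the next lemma. The first is a pointwise form of the invariance and cycle
tests of~\cite[\S3]{OAI}.

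\begin{lemma}[Four kinds of test]\label{lem:tests}
Each condition below is equivalent, under its stated hypothesis, to
passing one test.
\begin{enumerate}
\item \emph{Clause.} Let $\phi_1,\ldots,\phi_k$ be independent, let
$t_1,\ldots,t_k$ be constants, and suppose $\partial_{g_j}\phi_l=0$ for
$j\ne l$. The condition is that, for every $x$, at least one of the
equations $\partial_{g_j}\phi_j(x)=t_j$ holds.
\item \emph{Bit.} The function $\partial_g\phi$ takes values in $\{0,1\}$
and is invariant under $g$.
\item \emph{Rainbow.} For a component $\gamma$ of modulus $r$, the values
$\gamma(x+js)$, $0\le j<r$, are distinct for every $x$. We say that
$\gamma$ is \emph{rainbow along $s$}.
\item \emph{Permutation.} Suppose that $\gamma$ is as in \textup{(iii)}
and that $\gamma,\phi$ are independent. The condition is that
\[
 \Theta_x=\{(\gamma(x+js),\phi(x+js)):0\le j<r\}
\]
satisfies $\Theta_{x+w}=\Theta_x$ for every $x$. We say that $w$
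\emph{permutes $(\gamma,\phi)$ along $s$}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi:H\to H'$ be the joint homomorphism of the components involved,
and choose a preimage $\tilde\xi\in H$ of each $\xi\in H'$. Given a list
of $|H'|$ elements $a$ of $G$, the test formed by all $a+h$ with
$h\in\ker\pi$ is passed exactly when the values $\pi F(x+a)$ are distinct
for every $x$. It suffices to give these shorter lists.

In (i), subtracting suitable elements of $H$ from the $g_j$ reduces to
$t_j=0$. Use the list $\tilde\xi+\sum_j[\xi_{j+1}=0]g_j$, with $\xi\in H'$
and indices modulo $k$. Put $\delta_j=\partial_{g_j}\phi_j(x)$. We must
decide when the map
\[
 \xi\longmapsto\bigl(\xi_j+[\xi_{j+1}=0]\,\delta_j\bigr)_j
\]
is injective. If $\delta_j=0$, its value determines
$\xi_j,\xi_{j-1},\ldots$ in turn. If no $\delta_j$ vanishes, both $0$ and
$\delta=(\delta_j)_j$ are sent to $\delta$.

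In (ii), use $g,\tilde1-g,\tilde2,\ldots,\widetilde{n-1}$. The values are
distinct exactly when
$\{\partial_g\phi(x),1-\partial_g\phi(x-g)\}=\{0,1\}$.
In (iii), use $0,s,\ldots,(r-1)s$.
In (iv), use $js+\widetilde{(0,\xi)}+[\xi=0]w$, with $0\le j<r$ and
$\xi\in\Z_n$. The resulting values form the sets $\Theta_x+(0,\xi)$ for
$\xi\ne0$, together with $\Theta_{x+w}$. Since $\Theta_x$ is the graph of
a function $\Z_r\to\Z_n$, these sets are disjoint exactly when
$\Theta_{x+w}=\Theta_x$.
\end{proof}

A clause with $k=1$ imposes an equation $\partial_g\phi=t$. In
particular, the hypotheses of a longer clause can be imposed by tests,
and we always include them. A permutation test makes the multiset of
values $\phi(x+js)$, $0\le j<r$, invariant under $w$. It therefore implies
\begin{equation}\label{eq:zero-sum}
 \sum_{j=0}^{r-1}\partial_w\phi(x+js)=0\qquad(x\in G).
\end{equation}

\section{A puzzle on three families of lines}\label{sec:puzzle}
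Fix a prime $r$, and let $b$ be the least power of $r$ with $b\ge5$.
The alphabet $\Sigma_r$ consists of the pairs
$(k,u)\in\Z_b\times\Z_{b^2}$ such that $b\nmid u$ and either $k=0$ or
$u\equiv k\pmod b$. It has $2b(b-1)$ elements. Three symbols $(k_i,u_i)$
form an \emph{admissible triple} if $k_1+k_2+k_3=0$ and
\begin{equation}\label{eq:rule}
 u_i+u_j+\varepsilon u_l=0
 \quad\text{for some }\varepsilon\in\{0,1,b\}
 \text{ and some ordering }(i,j,l)\text{ of }(1,2,3).
\end{equation}
A \emph{filling} consists of three maps $\tau_i=(k_i,u_i):\Z\to\Sigma_r$
such that $(\tau_1(x_1),\tau_2(x_2),\tau_3(x_3))$ is admissible whenever
$x_1+x_2+x_3=0$. As in the Sudoku puzzles of~\cite{GT,GTU}, the intended
filling reads the digits of an integer after its trailing zeros are
removed, and periods are excluded by rescaling.

\begin{proposition}\label{prop:puzzle}
There is a filling $(\tau_i^*)$ with $k_i(x)=x\bmod b$. In every periodic
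filling, the three functions $k_i\bmod r$ are constant.
\end{proposition}

\begin{proof}
For $x\ne0$, put $u_i(x)=x/b^\nu\bmod b^2$, where $b^\nu$ is the largest
power of $b$ dividing $x$. Put $u_1(0)=u_3(0)=1$ and $u_2(0)=-1$.
The zero triple satisfies~\eqref{eq:rule} with $\varepsilon=0$. In any
other triple with sum zero, divide by the largest common power of $b$.
At least two entries are then not divisible by $b$. We take
$\varepsilon=0$ if $b^2$ divides the third entry, $\varepsilon=b$ if only
$b$ does, and $\varepsilon=1$ otherwise. This gives $(\tau_i^*)$.

Now consider a periodic filling. Comparing the triples with entries
$(x+1,y)$ and $(x,y+1)$ in two given positions shows that
$k_i(x)=\kappa x+k_i(0)$, with a common slope $\kappa$. Suppose that
$r\nmid\kappa$, so that $\kappa$ is a unit modulo $b$. After translating
the three maps by integers with sum zero, we have $k_i(x)=\kappa x$.
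Call an integer \emph{regular} if it is not divisible by $b$. Then
\begin{equation}\label{eq:leading}
 u_i(x)\equiv\kappa x\pmod b\qquad(x\text{ regular}).
\end{equation}
Among all periodic triples of maps $u_i:\Z\to\Z_{b^2}\setminus b\Z_{b^2}$
that satisfy~\eqref{eq:rule} on triples with sum zero, and
\eqref{eq:leading} for some unit $\kappa$, choose one with the least
common period $P>0$. Taking $x$ and $x+P$ both regular gives $b\mid P$.

\emph{The regular integers.}
If three regular integers have sum zero, \eqref{eq:leading} forces
$\varepsilon=1$ in~\eqref{eq:rule}. Consequently, for $i\ne j$,
\[
 u_i(x+h)-u_i(x)=u_j(y+h)-u_j(y)
\]
whenever $x,x+h,y,y+h,x+y+h$ are regular. Any two choices of $(i,x)$ with
$x,x+h$ regular can be compared with the same $(j,y)$, since $y$ need only
avoid four residues modulo $b$. The difference therefore depends only on
$h$. It is additive in $h$, as one sees by taking $x,x+h,x+h+h'$ regular.
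Together with~\eqref{eq:leading} and the triple $(1,1,-2)$, this gives
\[
 u_i(x)=\lambda x+b\nu_i\quad(x\text{ regular}),\qquad
 \lambda\equiv\kappa,\quad\nu_1+\nu_2+\nu_3\equiv0\pmod b.
\]

\emph{The multiples of $b$.}
Let $\lambda x+\nu_1\not\equiv0\pmod b$. Choose a regular $y$ with
$u_1(bx)\not\equiv\pm\kappa y\pmod b$, and put $z=-bx-y$. Then
\[
 u_2(y)+u_3(z)=-b(\lambda x+\nu_1)\ne0.
\]
Apply~\eqref{eq:rule} at $(bx,y,z)$. The value $\varepsilon=1$ is
impossible because $b\nmid u_1(bx)$. The choice of $y$ then forces $l=1$,
and the last display forces $\varepsilon=b$. By symmetry we conclude that
\[
 u_i(bx)\equiv\lambda x+\nu_i\pmod b
\]
whenever the right side is nonzero. Choose integers $\xi_i$ with sum zero
and $\lambda\xi_i+\nu_i\equiv0\pmod b$. The maps
$x\mapsto u_i(b(x+\xi_i))$ satisfy~\eqref{eq:rule}
and~\eqref{eq:leading}, and have period $P/b$. This contradicts the
choice of $P$.
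\end{proof}

\section{Cardinalities with five prime factors}\label{sec:five}

\begin{theorem}\label{thm:four}
Let $m$ be a product of four primes, not necessarily distinct. There is
an aperiodic system of order $m$ with $O(\log^2m)$ tests, on a group with
$O(\log^2m)$ generators.
\end{theorem}

Write $m=n_1n_2n_3r$, ordering the primes as follows. If they are
distinct, take $n_1<n_2<n_3<r$. Otherwise take $n_1=r$, and arrange that
$r=2$ or $n_2\ge3$. This is possible: we choose $r=2$ when $4\mid m$, and
otherwise at most one factor is $2$. Put
\[
 H=\Z_{n_1}\times\Z_{n_2}\times\Z_{n_3}\times\Z_r,
\]
and denote the coordinate components of a coloring by
$\alpha_1,\alpha_2,\alpha_3,\gamma$. We first store a filling in the
differences of the $\alpha_i$. We then prevent its residues $k_i\bmod r$
from being constant, by a separate argument for each of the two orderings.

\subsection{Registers and circuits}
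The group is $G=G_0\times\Z^{\mathcal R}\times H$, where $G_0$ is free on
$v_1,v_2,v_3,w_1,w_2$, and $\mathcal R$ is a finite set of
\emph{registers} to be enlarged as we proceed. Each register $c$ has a
basis vector $g_c$ and is placed \emph{on} one of the four components,
say $\phi$. We impose the bit test on $\partial_{g_c}\phi$ and require the
other three components to be invariant under $g_c$. The \emph{value} of
the register is
\[
 c(x)=\partial_{g_c}\phi(x)\in\{0,1\}.
\]
Two clauses make registers on different components have equal values;
we then call one a \emph{copy} of the other.

Given arbitrary functions $\phi^0$ on $G_0$ and $c:G_0\to\{0,1\}$, the
formulas
\begin{equation}\label{eq:standard}
 \phi(p,y,h)=\phi^0(p)+\sum_{c\text{ on }\phi}y_c\,c(p)+h_\phi
 \qquad(p\in G_0,\ y\in\Z^{\mathcal R},\ h\in H)
\end{equation}
define a coloring. It passes the tests attached to the registers and has
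the given register values. We call such colorings \emph{standard}.

A condition on registers is \emph{enforced} by new registers and tests if
two things hold. First, every solution satisfies the condition. Second,
if the old values in~\eqref{eq:standard} satisfy it, the new values can be
chosen so that the new tests are passed. The \emph{cost} is the number of
new registers and tests.

\begin{lemma}[Circuits]\label{lem:circuits}
Let a nonempty set $R\subset\{0,1\}^L$ be recognized by a Boolean circuit
of size at most $S$, where $S\ge L$. Let $a=(a_1,\ldots,a_L)$ be
registers, and let $\phi$ have modulus at least three. The following
conditions can be enforced at cost $O(S)$, with all new registers on
$\phi$.
\begin{enumerate}
\item The condition $a\in R$, if all $a_j$ are on $\phi$. The new
standard values are functions of $a$.
\item The condition $c=0\Rightarrow a\in R$, if $c$ is on $\phi$ and no
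$a_j$ is. The new standard values are functions of $a$ where $c=0$, and
are constant where $c=1$.
\end{enumerate}
If $\phi$ has modulus two, \textup{(ii)} holds with cost $O(L2^L)$.
\end{lemma}

\begin{proof}
Let $c,c'$ be on $\phi$. The bit test gives
$\phi(x+jg_c)=\phi(x)+jc(x)$, and hence
\[
 c'(x+jg_c)=c'(x)+j\bigl(c(x+g_{c'})-c(x)\bigr).
\]
If the last difference were $\pm1$, the right side would take at least
three values. Thus $c$ is invariant under $g_{c'}$. It follows that a
linear congruence $\sum_c\mu_cc=t$ among registers on $\phi$ is equivalent
to the one-term clause $\partial_g\phi=t$, where $g=\sum_c\mu_cg_c$.

The congruence $c+c'=1$ is a negation gate. Since the modulus is at least
three, the congruences
\[
 o_0+o_1+o_2=1,\qquad c+c'=o_1+2o_2
\]
determine three new registers uniquely, with $o_2=cc'$. These gates
evaluate the circuit, and we require its output to be one. This proves (i).

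For (ii), use (i) to introduce registers $a'\in R$ on $\phi$, and compute
the registers $a_{j,\varepsilon}=[c=0][a'_j=\varepsilon]$ for
$\varepsilon\in\{0,1\}$. Impose the clauses ``$a_{j,\varepsilon}=0$ or
$a_j=\varepsilon$''. They say that $a=a'$ wherever $c=0$. In a standard
coloring, take $a'=a$ there and a fixed element of $R$ elsewhere.

For modulus two, introduce a register $o_\rho$ on $\phi$ for each
$\rho\in R$. Impose $\partial_g\phi=1$, where
$g=g_c+\sum_\rho g_{o_\rho}$, and the clauses ``$o_\rho=0$ or
$a_j=\rho_j$''. If $c(x)=0$, telescoping the first equation gives
$o_\rho(x+g')=1$ for some $\rho$ and some sum $g'$ of basis vectors of
registers on $\phi$. The other components are invariant under $g'$, so
$a(x)=a(x+g')=\rho$. In a standard coloring, take $o_\rho=[c=0][a=\rho]$.
\end{proof}

Residues will be stored in binary, in strings of $O(\log r)$ registers.
Each relation used below involves a bounded number of arithmetic
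operations and comparisons on such strings. It therefore has a circuit of
size $O(\log^2r)$. When $r=2$, all strings have bounded length, so the
last assertion of Lemma~\ref{lem:circuits} gives bounded cost.

\subsection{Storing a filling}
Identify $\sum_iz_iv_i$ with $z\in\Z^3$, and put
\[
 s=v_1+v_2+v_3,\qquad
 x_1=z_2-z_3,\quad x_2=z_3-z_1,\quad x_3=z_1-z_2.
\]
The kernel of $x_i$ in $\Z^3$ is generated by $v_i$ and $s$, and
$(x_1,x_2,x_3)$ runs through all triples with sum zero.
Require $\alpha_i$ to be invariant under $v_i$, and $\gamma$ to be rainbow
along $s$. On $\alpha_i$ place registers for a symbol
$\tau_i=(k_i,u_i)$ and a residue $\bar k_i\in\Z_r$, and put a copy of each
of them on $\gamma$. Require that $(\tau_1,\tau_2,\tau_3)$ be an
admissible triple and that $\bar k_i=k_i\bmod r$. For this we use
Lemma~\ref{lem:circuits}(ii) with $\phi=\gamma$, the registers on the
$\alpha_i$ as inputs, and a register $c$ required to vanish.

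\begin{lemma}\label{lem:constant}
In a periodic solution of these tests, $\bar k_1,\bar k_2,\bar k_3$ are
constant on $\Z^3$, with sum zero.
\end{lemma}

\begin{proof}
The sum $\sum_{j=0}^{r-1}\gamma(x+js)$ is independent of $x$. Hence every
register $c$ on $\gamma$ satisfies
\[
 \sum_{j=0}^{r-1}c(x+js)\equiv0\pmod r.
\]
The $r$ terms belong to $\{0,1\}$, so they are equal. The same counting
step gives periodicity for tiles of prime cardinality; see Wang and
Wang~\cite[proof of Theorem~3.1]{WW}. Here it shows, through the copies,
that $\tau_i$ is invariant under $s$. It is also invariant under $v_i$, so
its restriction to $\Z^3$ is a function of $x_i$. The three functions form
a periodic filling, and Proposition~\ref{prop:puzzle} applies.
\end{proof}

Both solutions constructed below are standard and have
\begin{equation}\label{eq:model}
 \tau_i=\tau_i^*(x_i),\qquad\bar k_i=x_i\bmod r.
\end{equation}
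All registers introduced so far are then functions of $(x_1,x_2,x_3)$,
and so are invariant under $s,w_1,w_2$. No further register will be placed
on $\gamma$. We write $\omega_1,\omega_2$ for the coordinates of $G_0$
along $w_1,w_2$.

\subsection{A repeated prime}
Suppose that $n_1=r$. Then $\beta=\alpha_1+\gamma$ is a component of
modulus $r$. Impose
\begin{equation}\label{eq:carry}
 \partial_{w_1-s}\beta=0,\qquad\partial_{rs}\beta=1.
\end{equation}
Place registers $c,c'$ on $\alpha_2$, and use two clauses for each to
require
\[
 c=\partial_{w_1}\alpha_1,\qquad c'=1-\partial_{w_1}\alpha_1.
\]
For example, the clauses for $c$ are ``$c=0$ or
$\partial_{w_1}\alpha_1=1$'' and ``$c=1$ or $\partial_{w_1}\alpha_1=0$''.
Their hypotheses include the invariance of $\alpha_2$ under $w_1$.
Finally, place on $\alpha_3$ a string $\ell$ of the same length as
$\bar k_2$, and enforce
\begin{equation}\label{eq:equality}
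 c=0\ \Longrightarrow\ \ell\ne\bar k_2,\qquad
 c'=0\ \Longrightarrow\ \ell=\bar k_2.
\end{equation}
Here Lemma~\ref{lem:circuits}(ii) is used with $\phi=\alpha_2$ and with
the copy of $\bar k_2$ on $\gamma$. Since $r=2$ or $n_2\ge3$, the total
cost is $O(\log^2r)$.

\begin{lemma}\label{lem:repeated}
This system is aperiodic.
\end{lemma}

\begin{proof}
\emph{No solution is periodic.}
The rainbow test and~\eqref{eq:carry} give, modulo $r$,
\[
 \sum_{j=0}^{r-1}c(js)
 =\sum_{j=0}^{r-1}\partial_{w_1}\beta(js)
 =\sum_{j=0}^{r-1}\partial_s\beta(js)
 =\partial_{rs}\beta(0)=1.
\]
Thus $c$ is not constant on $\Z^3$. It is invariant under $v_1$ because it
equals $\partial_{w_1}\alpha_1$, and under $v_2$ because it is on
$\alpha_2$. By~\eqref{eq:equality}, $c=[\ell=\bar k_2]$, where $\ell$ is
invariant under $v_3$. In a periodic solution,
Lemma~\ref{lem:constant} would make $c$ invariant under $v_3$ on $\Z^3$ as
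well, a contradiction.

\emph{A solution exists.}
In addition to~\eqref{eq:model}, take $c=[r\mid z_3]$, $c'=1-c$ and
$\ell=-z_1\bmod r$. These values satisfy~\eqref{eq:equality}. Put
$\alpha_2^0=\alpha_3^0=0$ and
\[
 \alpha_1^0=\omega_1[r\mid z_3]-z_3+\Bigl\lfloor\frac{z_3}r\Bigr\rfloor,
 \qquad
 \gamma^0=\Bigl\lfloor\frac{\omega_1+z_3}r\Bigr\rfloor-\alpha_1^0.
\]
Neither $\alpha_i^0$ nor any register on $\alpha_i$ depends on $z_i$.
No register depends on $\omega_1$, so $\alpha_2$ is invariant under $w_1$
and $\partial_{w_1}\alpha_1=c$. The registers on $\alpha_1$ and $\gamma$
are also invariant under $s$, which gives~\eqref{eq:carry}.

It remains to check the rainbow test. The function $\gamma^0$ has period
$r$ in $z_3$. Write $\omega_1=ra+a'$, with $0\le a'<r$. For $0\le z_3<r$,
\[
 \gamma^0-a=z_3+[z_3\ge r-a']-a'[z_3=0].
\]
This map fixes $1,\ldots,r-a'-1$, raises each of $r-a',\ldots,r-1$ by one,
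and sends $0$ to $r-a'$ modulo $r$. It is a permutation of $\Z_r$.
\end{proof}

\subsection{Four distinct primes}
Now suppose that $n_1<n_2<n_3<r$. For $i=1,2$, place a register $c_i$ on
$\alpha_i$ and require $\alpha_i$ to be invariant under $w_i-g_{c_i}$.
This says that $\partial_{w_i}\alpha_i=c_i$. Require also that $w_i$
permute $(\gamma,\alpha_i)$ along $s$.

On $\alpha_3$ place two residues $\ell,\ell'\in\Z_r$. Put
$T_1=\{1,\ldots,n_1\lfloor r/n_1\rfloor\}\subset\Z_r$, and enforce
\begin{equation}\label{eq:guards}
 \ell+\ell'+\bar k_3=0,\qquad
 c_1=0\Rightarrow\ell'-\bar k_1\notin T_1,\qquad
 c_2=0\Rightarrow\bar k_2-\ell\in T_1.
\end{equation}
The first condition uses Lemma~\ref{lem:circuits}(i) on $\alpha_3$. The
others use part (ii) on $\alpha_1$ and $\alpha_2$, with the copies of
$\bar k_1,\bar k_2$ on $\gamma$. Only $n_1$ can equal two. In that case
$T_1=\Z_r\setminus\{0\}$, so the second condition reads
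$c_1=0\Rightarrow\ell'=\bar k_1$. We enforce it separately at each binary
digit, with $L=2$. The total cost is again $O(\log^2r)$.

\begin{lemma}\label{lem:distinct}
This system is aperiodic.
\end{lemma}

\begin{proof}
\emph{No solution is periodic.}
By~\eqref{eq:zero-sum}, $n_i$ divides $\sum_{j=0}^{r-1}c_i(js)$. Since
$n_i\nmid r$, there are $P,Q\in\Z^3$ with $c_1(P)=0$ and $c_2(Q)=0$.
Invariance under $v_1$ and $v_2$, respectively, gives
\[
 c_1(Q_1,P_2,P_3)=0,\qquad c_2(Q_1,P_2,Q_3)=0.
\]
In a periodic solution, Lemma~\ref{lem:constant} and the first condition
in~\eqref{eq:guards} show that $\ell'-\bar k_1=\bar k_2-\ell$ on $\Z^3$,
and that this function is invariant under $v_3$. Its value at the first
displayed point is outside $T_1$, and its value at the second is in $T_1$.
The points differ by a multiple of $v_3$, a contradiction.

\emph{A solution exists.}
Both numbers $n_i\lfloor r/n_i\rfloor$ exceed $r/2$. We can therefore
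choose $T_2\subset\Z_r$, of size divisible by $n_2$, with
$T_1\cup T_2=\Z_r$. Let $\pi_i$ be a permutation of $\Z_r$ that splits
$T_i$ into cycles of length $n_i$ and fixes the other points. Numbering
the points of each cycle gives a map $e_i:\Z_r\to\Z_{n_i}$ with
\[
 e_i(\pi_i\sigma)=e_i(\sigma)+[\sigma\in T_i].
\]
On $G_0$, put
\[
 \sigma_0=z_3\bmod r,\qquad
 \sigma_1=\pi_1^{\omega_1}\sigma_0,\qquad
 \sigma_2=\pi_2^{\omega_2}\sigma_1.
\]
In addition to~\eqref{eq:model}, take
\[
 \gamma^0=\sigma_2,\quad\alpha_3^0=0,\quad
 \alpha_i^0=e_i(\sigma_i),\quad c_i=[\sigma_i\in T_i]\quad(i=1,2),
\]
and $\ell=-z_1\bmod r$, $\ell'=z_2\bmod r$. Since $\pi_i$ preserves $T_i$,
we also have $c_i=[\sigma_{i-1}\in T_i]$.

The first condition in~\eqref{eq:guards} holds, and
$\ell'-\bar k_1=\bar k_2-\ell=\sigma_0$. If $c_1=0$, then
$\sigma_0\notin T_1$. If $c_2=0$, then $\sigma_1\notin T_2$, so $\sigma_1$
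and $\sigma_0$ belong to $T_1$. This verifies~\eqref{eq:guards}.
Neither $\alpha_i^0$ nor any register on $\alpha_i$ depends on $z_i$.
For $i=1,2$, no register on $\alpha_i$ depends on $\omega_i$, so
$\partial_{w_i}\alpha_i=c_i$. The component $\gamma$ is rainbow along $s$
because $\sigma_0\mapsto\sigma_2$ is a permutation.

For the permutation test, take points $x+js$ and $x+w_i+j's$, with
$0\le j,j'<r$, at which $\gamma$ has the same value. They have the same
$\sigma_2$. If $i=1$, they also have the same $\omega_2$, and hence the
same $\sigma_1$. In both cases $\alpha_i^0$ and $c_i$ agree at the two
points. If $c_i=1$, the remaining registers on $\alpha_i$ agree
by~\eqref{eq:model} and the constancy assertion of
Lemma~\ref{lem:circuits}(ii). If $c_i=0$, then $\sigma_{i-1}=\sigma_i$ at
both points. They therefore have the same $\sigma_0$; for $i=2$ we use
that they have the same $\omega_1$. Thus $j=j'$, and the registers on
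$\alpha_i$ agree because they do not depend on $\omega_i$.
By~\eqref{eq:standard}, $\alpha_i$ has the same value at the two points,
as required.
\end{proof}

Lemmas~\ref{lem:repeated} and~\ref{lem:distinct} prove
Theorem~\ref{thm:four}, since $G$ has $9+|\mathcal R|$ generators and
$r\le m$.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(i)}]
Let $\Omega(n)\ge5$, and let $m$ be the product of the four smallest
prime factors of $n$, with multiplicity. Then $N=n/m\ge n^{1/5}$.
The system in Theorem~\ref{thm:four} has $d,t=O(\log^2n)$, so
$N\ge C_0(dt)^3$ once $n$ exceeds an absolute constant.
Proposition~\ref{prop:stack} gives an aperiodic tile of $\Z^d$ with
$mN=n$ points.
\end{proof}

\section{Almost every cardinality in dimension three}\label{sec:three}
In a group with three generators we cannot give each register its own
direction. We give each symbol its own primes instead. Three devices in
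this section come from~\cite{OAI}: representing a symbol by dependence on
a low digit, shearing the corresponding high digit, and writing a prime
as a positive combination of two other primes.

Call $(q,r)$ a \emph{compatible pair} if $q=pp'$ is a product of two
distinct primes and $r$ is a prime of the form $ap+a'p'$, with $a,a'\ge1$.
Every prime $r>q$ has this form: choose $1\le a'<p$ with
$a'p'\equiv r\pmod p$. For a compatible pair, fix a permutation $\pi$ of
$\Z_r$ with $a$ cycles of length $p$ and $a'$ cycles of length $p'$.
Define $\delta:\Z_r\to\Z_q=\Z_p\times\Z_{p'}$ to be $(1,0)$ on the former
cycles and $(0,1)$ on the latter. Numbering the points of each cycle gives
a map $e:\Z_r\to\Z_q$ with
\begin{equation}\label{eq:cycles}
 e(\pi^j\sigma)=e(\sigma)+j\delta(\sigma)\qquad(j\in\Z,\ \sigma\in\Z_r).
\end{equation}

\begin{proposition}[Systems of squarefree order]\label{prop:cyclic}
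Let $(q,r)$ and $(q_{i,\tau},r_i)$ be compatible pairs, where $i=1,2,3$
and $\tau\in\Sigma_r$. Put $Q_i=\prod_\tau q_{i,\tau}$, and suppose that
\[
 m=qr\prod_{i=1}^3r_iQ_i
\]
is squarefree. Then a group with three generators carries an aperiodic
system of order $m$.
\end{proposition}

\begin{proof}
Let $X\cong\Z^2$ be the group of integer triples $x$ with sum zero. Put
\[
 v_1=(0,1,-1),\qquad v_2=(-1,0,1),\qquad v_3=(1,-1,0).
\]
Thus $v_i$ generates the kernel of $x_i$ and raises $x_{i+1}$ by one,
with indices modulo three. Take $G=X\times K$, where
\[
 K=\Z_q\times\Z_r\times
 \prod_{i=1}^3\Bigl(\Z_{r_i^2}\times\prod_\tau\Z_{q_{i,\tau}}\Bigr).
\]
The factors have coprime orders, so $K$ is cyclic and $G$ has three
generators. Let $f_i$ be the element $1$ of $\Z_{r_i^2}$, and obtain
$H\le K$ by replacing this factor by $\langle r_if_i\rangle\cong\Z_{r_i}$.
Then $|H|=m$. In the displayed order, denote the coordinate components by
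$\alpha,\gamma,\gamma_i,\alpha_{i,\tau}$. A \emph{prime part} of
$\alpha_{i,\tau}$ is its reduction modulo a prime divisor of $q_{i,\tau}$.

\emph{The tests.}
Choose integers $M_i,M$ with
\[
 Q_i\mid M_i,\quad M_i\equiv1\pmod{r_i^2},\qquad
 Q_1\mid M,\quad M\equiv1\pmod q.
\]
Put $s_i=f_i+M_iv_i$, $w_i=(1-M_i)v_i$, $s=-v_2$ and $w=Mv_1$.
Impose the following conditions, for all $i$ and $\tau$.
\begin{enumerate}
\item[(a)] A prime part of $\alpha_{i,\tau}$ with modulus $p$ is invariant
under $pv_i$, and under $f_j$ for $j\ne i$.
\item[(b)] At every point, $\partial_{v_i}\phi=1$ for some prime part
$\phi$ of one of the components $\alpha_{i,\tau'}$, $\tau'\in\Sigma_r$.
\item[(c)] The component $\gamma_i$ is rainbow along $s_i$, and $w_i$
permutes $(\gamma_i,\alpha_{i,\tau})$ along $s_i$.
\item[(d)] If $(\tau_1,\tau_2,\tau_3)$ is not admissible, then at every
point $\partial_{f_j}\alpha_{j,\tau_j}=0$ for some $j$.
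\item[(e)] The component $\gamma$ is rainbow along $s$, the vector $w$
permutes $(\gamma,\alpha)$ along $s$, and $\alpha$ is invariant under
$f_1$.
\item[(f)] If $\tau=(k,u)$, then at every point
$\partial_{f_1}\alpha_{1,\tau}=0$ or $\partial_w\alpha=\delta(k\bmod r)$.
\end{enumerate}
Here $\pi,e,\delta$ belong to the pair $(q,r)$. All these conditions are
covered by Lemma~\ref{lem:tests}. The hypotheses of the clauses (d) and
(f) follow from (a) and (e). In (b), for the prime part of modulus $p$,
replace $v_i$ by $jv_i$, where $j\equiv1\pmod p$ and $Q_i/p$ divides $j$.
By (a), this leaves its difference unchanged and makes the other prime
parts in the clause invariant.

\emph{A solution exists.}
Write $h,h',y_i,h_{i,\tau}$ for the coordinates of $K$. Put
\[
 \rho=\pi^{x_2}(x_1\bmod r),\qquad
 \gamma=\rho+h',\qquad\alpha=e(\rho)+h.
\]
For each $i$, let $\tau=\tau_i^*(x_i)$, and use the maps $\pi_{i,\tau}$,
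$e_{i,\tau}$ belonging to $(q_{i,\tau},r_i)$ to define
\[
 \rho_i=\pi_{i,\tau}^{x_{i+1}}(y_i\bmod r_i),\qquad
 \gamma_i=\rho_i+\Bigl\lfloor\frac{y_i-x_{i+1}}{r_i}\Bigr\rfloor,\qquad
 \alpha_{i,\tau}=e_{i,\tau}(\rho_i)+h_{i,\tau}.
\]
For $\tau'\ne\tau$, put $\alpha_{i,\tau'}=h_{i,\tau'}$. The floor term is
well defined modulo $r_i$, and translation by $r_if_i$ raises it by one.
These formulas therefore define a coloring.

Equation~\eqref{eq:cycles} gives (a) and (b). The floor term is invariant
modulo $r_i$ under both $s_i$ and $w_i$. Since $\pi_{i,\tau}^{M_i}$ is the
identity, $\rho_i$ runs through $\Z_{r_i}$ on any $r_i$ consecutive points
along $s_i$. This gives (c), and the same argument with $\rho$ gives (e).
The difference $\partial_{f_i}\alpha_{i,\tau'}$ can be nonzero only when
$\tau'=\tau_i^*(x_i)$. This proves (d), and also (f), because
$\partial_w\alpha=\delta(x_1\bmod r)$.

\emph{No solution is periodic.}
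Consider any solution. The component $\alpha_{i,\tau}$ is invariant under
$r_if_i\in H$, and under $M_iv_i$ by (a). Thus (c) says in particular
that the multiset
\[
 \{\alpha_{i,\tau}(x+jf_i):j\in\Z_{r_i}\}\qquad(x\in X)
\]
is invariant under $v_i$. Call $\tau$ \emph{$i$-active} at $x$ if this
multiset contains two different values. This property depends only on
$x_i$. If no symbol were $i$-active at $x$, every $\alpha_{i,\tau}$ would
have the same value at $x$ and $x+v_i$, contrary to (b). We may therefore
let $\tau_i(x_i)$ be the first $i$-active symbol in a fixed ordering of
$\Sigma_r$.

Given $x$, choose $j_i$ so that
$\partial_{f_i}\alpha_{i,\tau_i(x_i)}$ is nonzero at $x+j_if_i$. By (a),
all three differences are nonzero at $x+\sum_ij_if_i$. Condition (d) shows
that the $\tau_i$ form a filling. Condition (f) at $x+j_1f_1$, with the
invariance of $\alpha$ under $f_1$, gives
\[
 \partial_w\alpha(x)=\delta\bigl(k_1(x_1)\bmod r\bigr)\qquad(x\in X).
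\]
If the solution is periodic, so is the filling. By
Proposition~\ref{prop:puzzle}, the right side is then a nonzero constant
$\delta_0\in\Z_q$. Conditions (e) and~\eqref{eq:zero-sum} give
$r\delta_0=0$, which is impossible because $(r,q)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(ii)}]
Fix $0<\varepsilon<1$. Since the sum of the reciprocals of the primes
diverges, there are finite sets of primes
$\mathcal P_1,\mathcal P_2,\ldots$ with
\[
 \min\mathcal P_{j+1}>(\max\mathcal P_j)^2,\qquad
 \prod_{p\in\mathcal P_j}\Bigl(1-\frac1p\Bigr)<2^{-j}\varepsilon.
\]
Put $S=\max\{|\Sigma_r|:r\in\mathcal P_3\}$. The integers having a prime
divisor in each of $\mathcal P_1,\ldots,\mathcal P_{6S+6}$ have density
greater than $1-\varepsilon$. For such an integer $n$, choose one prime
divisor from each set. Use the first two for $q$ and the third for $r$.
Form the $q_{i,\tau}$ from disjoint pairs among the next $6S$, and use the
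last three for the $r_i$. The growth condition makes all the required
pairs compatible.

Hence $n$ is a multiple of one of finitely many integers $m$ covered by
Proposition~\ref{prop:cyclic}. By Proposition~\ref{prop:stack} with $d=3$,
all sufficiently large multiples of these integers are cardinalities of
aperiodic tiles of $\Z^3$. These cardinalities have lower density at least
$1-\varepsilon$, and $\varepsilon$ was arbitrary.
\end{proof}

For a concrete instance, take $(q,r)=(6,5)$, so that $|\Sigma_r|=40$.
Then $m$ has $3+3\cdot81=246$ prime factors. Stacking by a large prime
gives an aperiodic tile of $\Z^3$ whose cardinality is a product of $247$
distinct primes.

\section{Conclusion and open questions}\label{sec:conclusion}
Apart from finitely many exceptions, a cardinality that forces periodic
tilings in every dimension has at most four prime factors. In our
construction, three primes carry the three families of lines, a fourth
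checks the rule and supplies the base of the puzzle, and the remaining
factor pays for stacking. We do not claim that five is the least number
asked for in~\cite[Question~10.4]{GT}, and Theorem~\ref{thm:main}(i) says
nothing about integers with $2\le\Omega(n)\le4$.

Is every sufficiently large integer with four prime factors the
cardinality of an aperiodic tile? By Proposition~\ref{prop:stack}, it
would be enough to prove Theorem~\ref{thm:four} for all products of three
primes. Can the dimension in Theorem~\ref{thm:main}(i) be bounded
independently of $n$? Finally, is every integer with sufficiently many
distinct prime factors the cardinality of an aperiodic tile of $\Z^3$?
The proof in Section~\ref{sec:three} does not give this, because the
number of primes it uses grows with the base $r$.

\end{document}
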